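\documentclass[11pt,a4paper]{amsart}

\usepackage{a4wide}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}

\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Teich}{Teich}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Eq}{\mathbb S}
\newcommand{\chat}{\widehat{\C}}
\newcommand{\YY}{\mathcal Y}
\newcommand{\bd}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\title{Matings of post-singularly finite exponential maps}
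\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which pairs of post-singularly finite exponential maps can be mated. The mating exists if and only if the two maps do not lie in conjugate limbs and the singular orbit of neither map is connected by dynamic rays to the singular value of the other. The first condition is the one in the Rees--Shishikura--Tan theorem for quadratic polynomials. The second has no polynomial counterpart and cannot be omitted. The mating is a transcendental meromorphic map with two omitted values, unique up to affine conjugacy, and it has an invariant Peano curve. As an application, we show that $\pi i\tan z$ is a mating of $2\pi i e^z$ with itself.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We study the exponential maps $E_\kappa(z)=e^z+\kappa$, $\kappa\in\C$, and the problem of combining two of them into a single meromorphic dynamical system on the Riemann sphere $\chat$. The only finite singular value of $E_\kappa$ is its omitted value $\kappa$. The map is \emph{post-singularly finite} if the orbit of $\kappa$ is finite. In this case $\kappa$ is strictly preperiodic and the Julia set is the whole plane.

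For polynomials, such a combination is the \emph{mating} of Douady and Hubbard \cite{douady}. One glues the dynamical planes of two polynomials of the same degree along their circles at infinity, collapses the external rays to points, and asks whether the resulting map is conjugate to a rational function. The basic result is due to Rees, Shishikura and Tan \cite{rees,shishikura,tan}: two post-critically finite quadratic polynomials can be mated if and only if they do not lie in conjugate limbs of the Mandelbrot set. Matings have since been constructed for several classes with infinite critical orbits, see e.g.~\cite{AY,HT}, and we refer to \cite{questions,PM} for surveys. When both Julia sets are dendrites, the circle at infinity becomes an invariant Peano curve of the rational map. Milnor \cite{milnor} described an example in detail, and Meyer \cite{meyer} found such curves for high iterates of all expanding Thurston maps.

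Exponential maps are limits of unicritical polynomials of growing degree, and much of the combinatorial theory is available for them. Schleicher and Zimmer \cite{SZ1,SZ2} constructed their dynamic rays and proved landing theorems. Hubbard, Schleicher and Shishikura \cite{HSS} proved a version of Thurston's characterization theorem, which led to the classification of the post-singularly finite maps \cite{LSV,PRS}. See \cite{vS} for recent work on Thurston's theorem for other entire maps. The natural candidates for matings of exponential maps are the meromorphic maps with two asymptotic values and no critical points \cite{DK}, for which Chen, Jiang and Keen \cite{CJK} studied Thurston's iteration under a bounded geometry hypothesis. Recently, Drach, Mukherjee and Pardo-Sim\'on \cite{DMP} combined entire maps with Fuchsian groups into transcendental correspondences. However, we know of no construction in the literature of a mating of two transcendental entire maps.

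There are several reasons why the polynomial theory does not simply carry over. A post-singularly finite exponential map has no dendrite Julia set to be glued. Some of its rays do not land, and there is no analogue of the pinched disc model \cite{rempe}. Moreover, in infinite degree the two critical points of a polynomial mating merge into one essential singularity, which lies on the circle of gluing.

In this paper we solve the mating problem for all pairs of post-singularly finite exponential maps. To state the result, recall that dynamic rays are labelled by \emph{addresses} $s\in\Z^\N$. The addresses form a dense subset of a circle $\Eq=\R\cup\{*\}$, on which the shift acts as $\sigma(t)=4\tan(t/2)$, and this circle compactifies the dynamical plane to a closed disc. Given two post-singularly finite exponential maps $E_1,E_2$, we glue their discs by $t\mapsto -t$. We obtain a sphere $X$ and a universal covering
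\[
f\colon X\setminus\{*\}\to X\setminus\{v_1,v_2\},
\]
the \emph{formal mating}, where $v_i$ is the singular value of $E_i$. A \emph{ray} in $X$ is the union of a point $s\in\Eq$, the ray of $E_1$ with address $s$ and the ray of $E_2$ with address $-s$. The details are given in Section~\ref{sec:prelim}. Let $\approx$ be the smallest closed equivalence relation on $X$ for which every ray lies in one class.

\begin{defn}\label{defn:mating}
A transcendental meromorphic map $F\colon\C\to\chat$ is a \emph{mating} of $E_1$ and $E_2$ if there is a continuous map $\Phi\colon X\to\chat$ of degree one, whose fibres are exactly the classes of $\approx$, such that $\Phi(*)=\infty$ and $F\circ\Phi=\Phi\circ f$ on $\Phi^{-1}(\C)$.
\end{defn}

We say that $E_1$ and $E_2$ lie in \emph{conjugate limbs} if a fixed point of $E_1$ and a fixed point of $E_2$ are joined in $X$ by at least two periodic rays. Two (pre)periodic points of the dynamical planes are \emph{ray-connected} if they are joined in $X$ by a finite chain of (pre)periodic rays, each of which lands in both planes. Our main result is the following.

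\begin{ThmA}
Two post-singularly finite exponential maps $E_1,E_2$ have a mating if and only if the following conditions hold.
\begin{enumerate}[$($a$)$]
\item $E_1$ and $E_2$ do not lie in conjugate limbs.
\item No point $E_1^k(v_1)$, $k\ge0$, is ray-connected to $v_2$, and no point $E_2^k(v_2)$, $k\ge0$, is ray-connected to $v_1$.
\end{enumerate}
The mating is unique up to affine conjugacy.
\end{ThmA}

Condition (b) holds, for instance, when the rays landing at $v_1$ and $v_2$ have different eventual periods. For polynomials, a ray connection from a forward image of one critical value to the other merely produces a critical orbit relation. Here it would send an asymptotic value to the essential singularity, and we show that this is incompatible with the continuity of $\Phi$.

\begin{rem}
The maps $E_\kappa$ and $E_{\kappa+2\pi i}$ are conjugate by a translation, which adds $1$ to all entries of all addresses. Thus the choice of the parameters includes the choice of a gluing, and Theorem~A covers all of these gluings.
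\end{rem}

The next theorem describes the resulting maps.

\begin{ThmB}
Let $F$ be a mating of two post-singularly finite exponential maps. After an affine change of coordinate, $F=M\circ\exp$ for a M\"obius map $M$. The two omitted values of $F$ are strictly preperiodic, and the Julia set of $F$ is $\chat$. The restriction $\gamma=\Phi|_{\Eq}$ maps the circle $\Eq$ onto $\chat$, and
\[
\gamma(\sigma(t))=F(\gamma(t)),\qquad \gamma(t+2\pi)=\gamma(t)+2\pi i\qquad\text{whenever }\gamma(t)\ne\infty .
\]
The fibres of $\gamma$ over $\infty$ and over the prepoles of $F$ are countable. All its other fibres have uniformly bounded finite cardinality.
\end{ThmB}

Finally, we identify a classical tangent map as a mating, and show that the literal analogue of the Rees--Shishikura--Tan theorem is false.

\begin{ThmC}
Let $E(z)=e^z+\ln 2\pi-\frac{3\pi i}{2}$, which is conjugate to $2\pi ie^z$.
\begin{enumerate}[$($a$)$]
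\item The map $\pi i\tan z$ is the mating of $E$ with itself. In particular, there is a continuous surjection $\Gamma\colon\R\cup\{\infty\}\to\chat$ such that $\Gamma(2\tan x)=\pi i\tan\Gamma(x)$ whenever $\Gamma(x)\neq\infty$.
\item There are infinitely many post-singularly finite exponential maps $E_1$ such that $E_1$ and $E$ do not lie in conjugate limbs and have no mating.
\end{enumerate}
\end{ThmC}

The existence proof has the three stages known from the polynomial case \cite{rees,shishikura,tan}: exclusion of Levy cycles, Thurston's iteration, and convergence of successive lifts. In the second stage we adapt the strategy of \cite{HSS} to two omitted values. In the third, inverse branches near the essential singularity do not contract exponentially. Uniform convergence of pulled-back curves under slow contraction of this kind was proved in \cite{BFJK}, for boundaries of attracting basins, by means of a conformal metric with summable contraction rates. We use the same Cauchy scheme, with a counting argument in place of the metric.

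The paper is organized as follows. Section~\ref{sec:prelim} contains preliminaries and the construction of the formal mating. In Section~\ref{sec:rays} we derive the combinatorial consequences of conditions (a) and (b). In Section~\ref{sec:thurston} we prove a realization theorem for coverings with two singular values (Theorem~\ref{thm:real}). The map $\Phi$ is constructed in Section~\ref{sec:semi}. Theorems~A and~B are proved in Section~\ref{sec:proofAB}, and Theorem~C in Section~\ref{sec:proofC}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $\D(z,r)$ for the Euclidean disc. Diameters in $\chat$ are spherical, and on $X$ we fix any metric inducing the topology. A \emph{lift} of a path $\alpha$ under a map $h$ is a path $\alpha'$ with $h\circ\alpha'=\alpha$. A \emph{loop} in a graph is a simple closed curve.

A continuous surjection between spheres is \emph{monotone} if its fibres are connected. Then preimages of connected sets are connected, so the fibres are non-separating continua. A uniform limit of monotone maps between spheres is monotone. A compact subset of the sphere is connected if and only if all its complementary components are simply connected. We also use Janiszewski's theorem: if two compact subsets of the sphere have connected intersection and neither separates two given points, then their union does not separate them. For these facts see \cite{whyburn}.

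\subsection{Addresses and dynamic rays}

Let $\Eq=\R\cup\{*\}$ be the one-point compactification of $\R$. The map $\sigma(t)=4\tan(t/2)$ is a universal covering $\R\to\Eq$, with deck transformation $T(t)=t+2\pi$. Since $\sigma'\ge2$, each $s=s_1s_2\ldots\in\Z^\N$ corresponds to exactly one point $t$ with $|\sigma^{n-1}(t)-2\pi s_n|<\pi$ for all $n$, and we identify the two (cf.~\cite[Section~2]{RS}). Then $\sigma$ is the shift, the order of $\R$ is lexicographic, and $t\mapsto-t$ changes the signs of all entries. A lift of an arc of $\Eq$ under $\sigma^n$ avoids $\bigcup_{j<n}\sigma^{-j}(*)$. Hence
\begin{equation}\label{eq:arcs}
\text{the diameters of the lifts of arcs under $\sigma^n$ tend to $0$ uniformly as $n\to\infty$.}
\end{equation}

Let $E$ be a post-singularly finite exponential map. We use the following results from \cite{SZ1,SZ2}; see also \cite[Section~2]{PRS} and \cite[Sections~2 and~4]{LSV}.
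\begin{enumerate}[(R1)]
\item Each exponentially bounded address $s$, in particular each bounded one, has a \emph{dynamic ray} $g_s$. This is an injective curve, parametrized by an open interval, along which $\Re z\to+\infty$ and $\Im z\to 2\pi s_1$ at one end. The rays are pairwise disjoint, and their vertical order is the order of their addresses. We have $g_{T(s)}=g_s+2\pi i$, and $E$ maps $g_s$ bijectively onto $g_{\sigma(s)}$. On each closed tail of a ray, $E^n\to\infty$ uniformly.
\item Each periodic ray lands at a periodic point. Each periodic (resp.~strictly preperiodic) point is the landing point of at least one and at most finitely many (pre)periodic rays. These are periodic (resp.~strictly preperiodic), and have the same period and preperiod.
\item Let $g_u$ be a preperiodic ray landing at the singular value. Two periodic rays $g_s,g_t$ land together if and only if, for every $n\ge0$, the points $\sigma^n(s)$ and $\sigma^n(t)$ lie in the same component of $\R\setminus\sigma^{-1}(u)$.
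\end{enumerate}

\subsection{The formal mating}

Straighten the tails of the countably many periodic rays of $E$ one after another, outside larger and larger discs. This identifies $\C$ with an open disc $H$ bounded by $\Eq$, in such a way that each periodic ray ends radially at its address (see \cite[Section~2]{bonatti} for the general construction). The regions between two periodic tails, cut off by a crosscut, form neighbourhood bases at the points of $\Eq$. By (R1), every ray converges to its address, and the translation by $2\pi i$ extends to a homeomorphism $T$ of $\overline H$.

The map $E$ sends the far part of the region between $g_s$ and $g_{T(s)}$ homeomorphically onto a neighbourhood of infinity slit along $g_{\sigma(s)}$, preserving the order of tails. Hence $E$, extended by $\sigma$, is a local homeomorphism of $\overline H\setminus\{*\}$ onto $\overline H\setminus\{\kappa\}$. Its fibres are the orbits of $T$, so it is a covering.

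Given $E_1,E_2$, let $X$ be the sphere obtained from $\overline H_1$ and $\overline H_2$ by identifying $t\in\bd H_1$ with $-t\in\bd H_2$. We orient $X$ by the two complex structures and parametrize the equator $\Eq$ as $\bd H_1$. The maps $E_1,E_2$ define an orientation-preserving universal covering
\[
f\colon X\setminus\{*\}\to X\setminus\{v_1,v_2\},
\]
which preserves both hemispheres and equals $\sigma$ on the equator. Its deck group is generated by the homeomorphism $T$ of $X$ which equals $z+2\pi i$ on $H_1$ and $z-2\pi i$ on $H_2$. The rays in $X$ are $R_s=g^1_s\cup\{s\}\cup g^2_{-s}$.

\begin{lem}\label{lem:basic}
The following hold.
\begin{enumerate}[$($a$)$]
\item For each $x\in X$ there is $t\in\Eq$ with $x\approx t$.
\item If $\alpha$ is a compact subarc of a ray, then $\diam f^n(\alpha)\to0$.
\end{enumerate}
\end{lem}
\begin{proof}
The union of the rays of $E_i$ is backward invariant, and hence dense in the Julia set $\C$. So $x=\lim x_n$ with $x_n\in R_{t_n}$, and we can assume $t_n\to t$. Since $\approx$ is closed, (a) follows. The arcs $f^n(\alpha)$ approach the equator uniformly and do not cross any periodic ray. As periodic addresses are dense in $\Eq$, this gives (b).
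\end{proof}

\subsection{Ray classes}

Consider the bipartite graph whose vertices are the (pre)periodic points in $H_1\cup H_2$, and whose edges are the closures of the (pre)periodic rays which land both in $H_1$ and in $H_2$. Its components are called \emph{ray classes}. Thus two vertices are ray-connected when they lie in the same class. The map $f$ sends edges homeomorphically onto edges. By (R2), all (pre)periodic rays at the vertices of a class have the same period and preperiod.

Fix a preperiodic ray $R_{u^i}$ landing at $v_i$, and let $\ell_i\subset\overline H_i$ be its closed half, from $v_i$ to $u^i$. The components of $\R\setminus\sigma^{-1}(u^i)$ are called \emph{$i$-intervals}. They have the form $(ku^i,(k+1)u^i)$, where juxtaposition denotes concatenation. For periodic $s,t$, we write $s\sim_it$ if $R_s$ and $R_t$ land at the same point of $H_i$. By (R3), $s\sim_it$ implies, for every $j\ge1$,
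\begin{equation}\label{eq:entries}
|s_j-t_j|\le1,\qquad\text{and}\qquad \sigma^j(t)<u^i<\sigma^j(s)\quad\text{if }s_j<t_j .
\end{equation}
The set $\overline H_i\setminus\ell_i$ is simply connected and meets $\Eq$ in an arc. Therefore
\begin{equation}\label{eq:strip}
\text{a connected subset of $\overline H_i\setminus(\{*\}\cup f^{-1}(\ell_i))$ meets at most one $i$-interval.}
\end{equation}

\begin{lem}\label{lem:finite}
Every periodic ray class is a finite graph.
\end{lem}
\begin{proof}
Let $s\sim_it$, $s\ne t$, and let $m$ exceed their period. Take the largest $j<m$ with $s_j\ne t_j$. By \eqref{eq:entries}, $u^i$ lies between $\sigma^j(s)$ and $\sigma^j(t)$, which share their first $m-j-1$ entries. So the entry $u^i_{m-j}$ lies between $s_m$ and $t_m$, and $|s_m|\le 1+\max_n|u^i_n|$. Thus, in a class with more than one edge, all addresses have the same period and uniformly bounded entries.
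\end{proof}

\section{Loops of rays and Levy curves}\label{sec:rays}

\subsection{Invariant graphs}

By an \emph{invariant graph} we mean a non-empty finite union $G$ of periodic edges, with no vertex of degree one, such that $f(G)=G$. Then $f|_G$ is a homeomorphism. The components of $X\setminus G$ are the \emph{faces} of $G$. Every face meets the equator, since the equator crosses every edge.

Each side of a loop in $G$ contains a simply connected face. Indeed, a minimal Jordan domain in that side which is bounded by a loop of $G$ is a face, because $G$ has no vertex of degree one.

\begin{lem}\label{lem:faces}
Let $G$ be an invariant graph. Its simply connected faces can be listed as $D_0,\ldots,D_m$, $m\ge1$, so that $\ell_1\cup\ell_2\subset D_0$ and $f$ maps $\overline D_j$ homeomorphically onto $\overline D_{j+1}$, and $D_j$ onto $D_{j+1}$, for $j<m$.
\end{lem}
\begin{proof}
Every loop of $G$ has a closed lift under $f$, so it does not separate $v_1$ from $v_2$. Hence $v_1,v_2$, and with them $\ell_1,\ell_2$, lie in one face $C$. Join $v_1$ to $v_2$ by an arc $\eta\subset C$, and let $\xi_k=T^k\circ\xi_0$, $k\in\Z$, be the branches of $f^{-1}$ on $X\setminus\eta$.

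Let $D\ne C$ be a simply connected face. As $\bd D$ is connected, $(f|_G)^{-1}$ agrees on it with some $\xi_k$. The domain $D'=\xi_k(D)$ is disjoint from $G$ and has its boundary in $G$, so it is again a simply connected face. There are finitely many faces, and each contains an arc of $\Eq$. By \eqref{eq:arcs}, the sequence $D,D',D'',\ldots$ must therefore end at $C$, and it has no repetitions. Every such sequence, read backwards, has the form $C,f(C),f^2(C),\ldots$, so the longest one contains all simply connected faces. There are at least two of them.
\end{proof}

In the next lemma we pass from periodic loops to a fixed ray class. It plays the role of the reduction to a good Levy cycle in \cite{tan}.

\begin{lem}\label{lem:connected}
If there is an invariant graph, then there is a connected one.
\end{lem}
\begin{proof}
We keep the notation of the previous proof. The set $K=X\setminus D_0$ is a non-separating continuum. The sets $\xi_k(K)$ are disjoint non-separating continua, and their union contains $G$. Let $\xi$ be the branch with $\xi(D_1)=D_0$. By the Schoenflies theorem, $\xi|_K$ extends to a homeomorphism $h$ of $X$. Put $B=h(D_0)=X\setminus\xi(K)$.

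The domain $B$ contains a simply connected face. Indeed, if $G\subset\xi(K)$, then $G=\xi(G)\supset\bd B$, and $B$ itself is a face. Otherwise another set $\xi_k(K)\subset B$ contains a component of $G$, and hence contains a loop of $G$ together with one of its sides.

Let $q-1$ be the least index with $D_{q-1}\subset B$. Then $q\ge2$, and $D_j=\xi(D_{j+1})$ for $j<q-1$. Therefore
\begin{equation}\label{eq:cyclic}
D_j\subset h(D_{j+1}),\qquad j\in\Z/q\Z .
\end{equation}
The set $\Lambda_0=X\setminus(D_0\cup\dots\cup D_{q-1})$ is a continuum in $K$, and $h(\Lambda_0)\subset\Lambda_0$ by \eqref{eq:cyclic}. So the continua $\Lambda_n=h^n(\Lambda_0)=\xi^n(\Lambda_0)$ decrease to a continuum $\Lambda$ with $\xi(\Lambda)=\Lambda$. By \eqref{eq:cyclic}, each $\Lambda_n$ separates $D_0$ from $D_1$, and hence so does $\Lambda$.

The set $\Lambda_0\cap\Eq$ has finitely many components, and $\Lambda_n\cap\Eq=\xi^n(\Lambda_0\cap\Eq)$. By \eqref{eq:arcs}, the set $A=\Lambda\cap\Eq$ is finite. It is non-empty since $D_0$ and $D_1$ meet $\Eq$, and it is permuted by $\sigma$. Furthermore, $f(\Lambda)=\Lambda\subset K$, so $\Lambda$ avoids $*$ and $f^{-1}(\ell_1\cup\ell_2)$. By \eqref{eq:strip} and (R3), any two points of $A$ in one component of $\Lambda\cap\overline H_i$ are $\sim_i$-equivalent.

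Form a graph whose vertices are the components of $\Lambda\cap\overline H_1$ and of $\Lambda\cap\overline H_2$, with one edge for each $a\in A$, joining the two components which contain $a$. Since $\Lambda$ is a continuum, every component meets $A$, and the graph is finite and connected. No single component separates two points of $\Eq\setminus A$, as these can be joined through the opposite hemisphere. If the graph were a tree, then repeated use of Janiszewski's theorem would give the same for $\Lambda$, which is false. So the graph contains a loop.

The graph $\bigcup_{a\in A}\overline{R_a}$ is obtained from this one by identifying vertices. Hence it is connected and contains a loop, and $f$ maps it onto itself. It remains to delete successively the edges ending at vertices of degree one.
\end{proof}

\begin{prop}[{\bf Loops of periodic rays}{}]\label{prop:loops}
If a periodic ray class contains a loop, then $E_1$ and $E_2$ lie in conjugate limbs.
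\end{prop}
\begin{proof}
The union of the forward images of the loop is an invariant graph. By Lemma~\ref{lem:connected}, there is a connected invariant graph $G$. All its faces are simply connected, so they are the domains $D_0,\ldots,D_m$ of Lemma~\ref{lem:faces}.

The map $f|_G$ preserves the cyclic order of edges at each vertex, so it extends to an orientation-preserving cellular homeomorphism of $X$. This sends $D_j$ to $D_{j+1}$ for $j<m$, and hence $D_m$ to $D_0$. It also preserves the direction of edges from $H_1$ to $H_2$. By the Hopf trace formula, each of its iterates satisfies
\[
\#\{\text{fixed vertices}\}-\#\{\text{fixed edges}\}+\#\{\text{fixed faces}\}=2 .
\]
Thus $f$ fixes at least two vertices, and then $f^{m+1}$ fixes an edge. Since $G$ is connected and cyclic orders are preserved, $f^{m+1}$ fixes all edges.

The edges at a vertex $x\in H_i$ cut $\overline H_i$ into closed \emph{sectors}. Each sector is bounded by two half-edges and an arc of $\Eq$, its \emph{base}. The action of $f$ near the vertices defines a permutation $S\mapsto S^+$ of the sectors, whose $(m+1)$-st power is trivial. If $v_i\notin S^+$, then $S$ is a homeomorphic lift of $S^+$. If $v_i\in S^+$, then the closure of $\overline H_i\setminus S$ is a homeomorphic lift of the closure of $\overline H_i\setminus S^+$, so the base of $S$ contains $*$.

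Call a sector \emph{empty} if its base meets $G$ only at the endpoints. Then its interior is disjoint from $G$. A sector of $\overline H_i$ which is minimal under inclusion is empty. If $S^+$ is empty and $v_i\notin S^+$, then $S$ is empty. Pulling back repeatedly and using \eqref{eq:arcs}, we find an empty sector $S_i$ containing $v_i$, for $i=1,2$. Its interior lies in $D_0$. By Lemma~\ref{lem:faces}, $S_i'=f^m(S_i)$ is an empty sector. Since $(S_i')^+=S_i$, the base of $S_i'$ contains $*$.

It follows that $S_1'$ and $S_2'$ have the same base, namely the closure of the component of $\Eq\setminus G$ which contains $*$. So the interior of $S_1'\cup S_2'$ is a face bounded by two edges. The faces are permuted transitively, so all of them are bounded by two edges. By Euler's formula, $G$ has exactly two vertices. Both are fixed, and they are joined by $m+1\ge2$ periodic rays.
\end{proof}

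\subsection{Absence of Levy curves}

In the rest of this section we assume conditions (a) and (b) of Theorem~A. Let $\YY$ be the union of the ray classes of the points $f^k(v_i)$, $k\ge0$, $i=1,2$.

\begin{lem}\label{lem:trees}
The set $\YY$ is a union of at least three disjoint finite trees, and contains $\ell_1\cup\ell_2$. The points $v_1,v_2$ lie in different trees. The map $f$ sends each of the trees homeomorphically onto one which contains neither $v_1$ nor $v_2$.
\end{lem}
\begin{proof}
For $k\ge1$, the class of $f^k(v_i)$ does not contain the other singular value, by (b). It does not contain $v_i$ either, because the preperiods differ. By Lemma~\ref{lem:finite} and Proposition~\ref{prop:loops}, a periodic class is a finite tree, and it contains all (pre)periodic rays which land at its vertices. Suppose that the class of $f^{k+1}(v_i)$ has these two properties. As it avoids $v_1,v_2$, it has a homeomorphic lift through $f^k(v_i)$. The lift has the same properties, so it is the class of $f^k(v_i)$. Thus downward induction on $k$ covers all the classes. Finally, the classes of $v_1,v_2$ are distinct by (b), and are not periodic.
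\end{proof}

\begin{prop}[{\bf Absence of Levy curves}{}]\label{prop:levy}
Let $c$ be a closed curve in $X\setminus\YY$. Suppose that some lift of $c$ under $f^p$, $p\ge1$, is closed and freely homotopic to $c$ in $X\setminus\YY$, up to orientation. Then $c$ is null-homotopic, or homotopic into every neighbourhood of one tree of $\YY$.
\end{prop}
\begin{proof}
Call the components of $\Eq\setminus\YY$ \emph{gates}, and the components of $\overline H_i\setminus\YY$ \emph{rooms}. Rooms are simply connected, and each gate lies in one room on either side. So $X\setminus\YY$ is homotopy equivalent to the graph with rooms as vertices and gates as edges.

Suppose that $c$ is not null-homotopic. After a homotopy, $c$ consists of paths $c_j$, $j\in\Z/L\Z$, where $c_j$ runs in a room $\Omega_j$ from $t_j\in J_j$ to $t_{j+1}\in J_{j+1}$. Here the $J_j$ are gates, the rooms alternate between the hemispheres, and $L$ is minimal. By homotopy lifting, $c$ has an infinite sequence of successive closed lifts under $f^p$, all homotopic to $c$. Each consists of $L$ paths of the same kind. By the uniqueness of cyclically reduced edge paths, its sequence of gates is a rotation or a reflection of $(J_j)$. Two of these sequences coincide. So, replacing $c$ by a lift and $p$ by a multiple, we can assume that the lift $c'_j$ of $c_j$ runs from $J_j$ to $J_{j+1}$ for every $j$.

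Let $\xi_j$ be the branch of $f^{-p}$ on $\Omega_j$ which takes $c_j$ to $c_j'$. Since $f(\YY)\subset\YY$, it maps each of $\Omega_j,J_j,J_{j+1}$ into itself. Moreover, $\xi_j=\xi_{j+1}$ on $J_{j+1}$. By \eqref{eq:arcs}, the points $\xi_j^N(t_j)$ converge to a periodic address $a_j\in\overline J_j$. Let $\Omega_j\subset\overline H_i$. For $n<Np$, the path $f^n\circ\xi_j^N\circ c_j$ avoids $*$ and $f^{-1}(\ell_i)$. Using \eqref{eq:strip} and letting $N\to\infty$, we see that $\sigma^n(a_j)$ and $\sigma^n(a_{j+1})$ lie in the same $i$-interval. Hence $a_j\sim_ia_{j+1}$. So all $a_j$ lie in one periodic class $Y$, which is a tree by Proposition~\ref{prop:loops}.

If $Y\cap\YY=\emptyset$, then $a_j\in J_j$, and the path in $Y\cap\overline H_i$ from $a_j$ to $a_{j+1}$ lies in $\Omega_j$. Then $c$ is homotopic to a closed path in the tree $Y$, contrary to our assumption.

So $Y\subset\YY$, and $a_j$ is an endpoint of $J_j$. The half-edges of $Y$ in $\overline H_i$ which start at $a_j$ and $a_{j+1}$ end at a common vertex $x$. The room $\Omega_j$ lies in one component of the complement in $\overline H_i$ of the edges at $x$. Following the boundary of this component closely, we can join points of $J_j$ near $a_j$ to points of $J_{j+1}$ near $a_{j+1}$ by a path in $\Omega_j$ which is arbitrarily close to $Y$. These paths form a curve homotopic to $c$.
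\end{proof}

\section{Coverings with two singular values}\label{sec:thurston}

Let $P\subset\chat$ be a set of $N\ge3$ points. Consider a map
\[
\Theta=M\circ\exp\circ\chi,
\]
where $M$ is a M\"obius map and $\chi$ is an orientation-preserving homeomorphism of $\chat$. We assume that $w_1=M(0)$ and $w_2=M(\infty)$ belong to $P$, that $\infty\notin\chi(P)$, and that $\Theta(P)\subset P$. A simple closed curve $c$ in $\chat\setminus P$ is \emph{essential} if each of its sides contains at least two points of $P$. It is a \emph{Levy curve} if, in addition, some lift of $c$ under an iterate of $\Theta$ is closed and homotopic to $c$ in $\chat\setminus P$, up to orientation.

\begin{thm}[{\bf Realization}{}]\label{thm:real}
If $\Theta$ has no Levy curve, then there are orientation-preserving homeomorphisms $\psi_0,\psi_1$ of $\chat$, isotopic relative to $P$, and a M\"obius map $M'$, such that
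\[
\psi_0\circ\Theta=M'\circ\exp\circ\psi_1,\qquad M'(0)=\psi_0(w_1).
\]
The class of $\psi_0$ in the Teichm\"uller space $\Teich(\chat,P)$ is unique.
\end{thm}

As in \cite{HSS}, we show that a quadratic differential which is almost not contracted must be concentrated at small scales, and that this produces a Levy curve.

\subsection{Push-forward of quadratic differentials}

We identify a differential $q(z)\,dz^2$ with the function $q$. The \emph{mass} of $q$ on a set is the area integral of $|q|$ over it, and $\|q\|$ is the total mass.

\begin{lem}\label{lem:conc}
Let $q_n\not\equiv0$ be rational functions with at most $N$ poles, such that $\|q_n\|\le1$ and $\|q_n\|-\|\exp_*q_n\|\to0$. Then there are $\varepsilon_n\to0$ and sets $S_n$, each a union of at most $2N$ Euclidean discs of radius $\varepsilon_n$, such that the mass of $q_n$ outside $S_n$ tends to $0$.
\end{lem}
\begin{proof}
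Let $Q_n(z)=\sum_{k\in\Z}q_n(z+2\pi ik)$, and let $\omega_n$ be a $2\pi i$-periodic measurable function with $|\omega_n|=1$ and $\omega_nQ_n=|Q_n|$. Put $\lambda_n=|q_n|-\Re(\omega_nq_n)\ge0$. Then $\int_\C\lambda_n=\|q_n\|-\|\exp_*q_n\|\to0$, and
\begin{equation}\label{eq:pair}
|q_n(z)|+|q_n(z')|-|q_n(z)+q_n(z')|\le\lambda_n(z)+\lambda_n(z')\qquad\text{for }z'-z\in2\pi i\Z .
\end{equation}

By integrability, $q_n$ has at most $2N$ finite zeros and poles, counted with multiplicity. It suffices to show that, for each $\varepsilon>0$, the mass outside their $\varepsilon$-neighbourhood tends to $0$. Suppose not. After translating and passing to a subsequence, we have
\[
q_n(z)=c_n\prod_l(z-a_{l,n})^{e_l},\qquad e_l=\pm1,\quad a_{1,n}=0,
\]
and the mass of $q_n$ on $V_n=\{z:\varepsilon\le|z|\le|z-a_{l,n}|\text{ for all }l\}$ is bounded away from $0$. On $V_n$, the ratio of $|z-a_{l,n}|$ to $\max(|z|,|a_{l,n}|)$ lies in $[\frac12,2]$. Hence
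\[
\inf_n\int_\varepsilon^\infty m_n(\rho)\,\frac{d\rho}\rho>0,\qquad\text{where}\quad m_n(\rho)=|c_n|\rho^2\prod_l\max(\rho,|a_{l,n}|)^{e_l}.
\]
For any $\rho_n\ge\varepsilon$, a subsequence of the functions $\rho_n^2q_n(\rho_n\zeta)/m_n(\rho_n)$ converges to a rational function $\hat q\not\equiv0$, locally uniformly outside a finite set. This is seen factor by factor. Let $L=10+2\pi/\varepsilon$. We claim that, along a subsequence, $\rho_n$ can be chosen so that
\begin{equation}\label{eq:scale}
\hat q\text{ is non-constant}\qquad\text{and}\qquad\int_{\rho_n\le|z|\le L\rho_n}\lambda_n=o(m_n(\rho_n)).
\end{equation}

If $\sup_{\rho\ge\varepsilon}m_n(\rho)\not\to0$, choose $\rho_n$ with $m_n(\rho_n)$ bounded away from $0$. By Fatou's lemma, $\hat q$ is integrable, and \eqref{eq:scale} follows.

Suppose now that $\sup_{\rho\ge\varepsilon}m_n(\rho)\to0$. The numbers $|a_{l,n}|$ cut $[\varepsilon,\infty)$ into boundedly many intervals, on each of which $m_n$ is a constant times an integer power of $\rho$. An interval with a non-zero exponent contributes at most $\sup_{\rho\ge\varepsilon} m_n(\rho)$ to the integral, and the unbounded interval has a negative exponent. So there is an interval $[r_n,r_n']$ on which $m_n$ is constant and $m_n\ln(r_n'/r_n)$ is bounded away from $0$. In particular, $r_n'/r_n\to\infty$. The middle third of this interval, in the logarithmic scale, contains a number of disjoint intervals $[\rho,L\rho]$ comparable to $\ln(r_n'/r_n)$. Choose the one for which the integral in \eqref{eq:scale} is the smallest. Then $\hat q$ is a multiple of $\zeta^{-2}$, and \eqref{eq:scale} holds again.

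We can assume that $2\pi\lceil\rho_n\rceil/\rho_n\to t\in[2\pi,2\pi+2\pi/\varepsilon]$. Apply \eqref{eq:pair} to $z=\rho_n\zeta$ and $z'=z+2\pi i\lceil\rho_n\rceil$, where $\zeta$ ranges over a small disc in $\{1<|\zeta|<2,\ \Im\zeta>0\}$. Integrating and using \eqref{eq:scale}, we obtain $|\hat q(\zeta)|+|\hat q(\zeta+it)|=|\hat q(\zeta)+\hat q(\zeta+it)|$ on this disc. So the rational function $\hat q(\zeta+it)/\hat q(\zeta)$ is real on an open set, and hence constant. Its value at infinity is $1$. Thus $\hat q$ is periodic, and therefore constant, which contradicts \eqref{eq:scale}.
\end{proof}

\subsection{Contraction of the pull-back map}

For $\tau=[\psi]\in\Teich(\chat,P)$, the covering $\psi\circ\Theta$ can be written as $F_\tau\circ\psi'$, where $\psi'$ is an orientation-preserving homeomorphism, $F_\tau=M_\tau\circ\exp$ and $M_\tau(0)=\psi(w_1)$. The pull-back map is $\Sigma(\tau)=[\psi']$. It acts on Beltrami coefficients by pull-back under $F_\tau$. Hence it is holomorphic, and its coderivative is the push-forward $(F_\tau)_*$ of integrable quadratic differentials with poles at the marked points (see \cite{DH,HSS}). In particular, $\Sigma$ does not increase the Teichm\"uller distance $d$.

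\begin{prop}\label{prop:contr}
Suppose that $N\ge4$ and $\Theta$ has no Levy curve. Let $k=N-2$. Then for every $d_0>0$,
\[
\sup\{\|D\Sigma^k(\tau)\|:d(\tau,\Sigma(\tau))\le d_0\}<1 .
\]
\end{prop}
\begin{proof}
Suppose that the norms tend to $1$ along a sequence $\tau_n$. We suppress the index $n$ and pass to subsequences freely. For $0\le j\le k$, let \emph{sphere $j$} be a marked sphere representing $\Sigma^{k-j}(\tau)$. We choose the coordinates so that $\Theta$ induces maps $F_j=M_j\circ\exp$ from sphere $j$ to sphere $j+1$. There is a differential $q_0$ of norm $1$ on sphere $0$ such that the norms of $q_{j+1}=(F_j)_*q_j$ tend to $1$.

Lemma~\ref{lem:conc} gives sets $S_j$ in the spheres $j<k$. Call a point of sphere $0$ \emph{good} if its image in sphere $j$ lies in $S_j$ for every $j<k$, and \emph{bad} otherwise. The image of the measure $|q_0|$ in sphere $j$ dominates $|q_j|$, and their total masses differ by $o(1)$. Hence the mass of $q_0$ on the bad set tends to $0$.

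Suppose that the marked points of a sphere converge in some sequence of charts. A \emph{node} is a limit of at least two marked points. We call the charts \emph{balanced} if no point is the limit of $N-1$ marked points. Equivalently, there are at least three limit points or at least two nodes. We will find affine charts $A_j(\zeta)=x_j+r_j\zeta$ of the spheres $0,\ldots,k$ such that
\begin{enumerate}[(i)]
\item the charts $A_j$ are balanced,
\item the spherical area of the image of the good set, measured in the chart $A_j$, is bounded away from $0$.
\end{enumerate}

\smallskip\noindent\emph{The chart $A_0$.}
Take an auxiliary coordinate on sphere $0$ in which one marked point is $\infty$, while the others lie in the closed unit disc and include $0$ and $1$. For a finite marked point $p$, let $\delta_p\le 1$ be its distance from the other ones. The sets $\D(p,\delta_p/2)$ and $\{|z|>2\}$ are disjoint. The circular means of $|(z-p)q_0(z)|$ increase with the radius, and similarly at infinity. So the sets $\D(p,\delta_p/8)$ and $\{|z|>8\}$ together carry mass at most $1/4$.

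For $x$ outside these smaller sets, let $r(x)$ be the distance from $x$ to the marked set. By the Besicovitch covering theorem, we can choose such an $x$ so that the bad set carries a proportion $o(1)$ of the mass of $\D(x,r(x)/2)$. Use the chart $\zeta=(z-x)/r(x)$. Two marked points lie within distance $9r(x)$ of $x$, and the set of finite marked points has diameter at least $1\ge r(x)/8$. So the chart is balanced. In this chart, $q_0$ has bounded degree and no poles in the unit disc. Hence suitable multiples of $q_0$ converge uniformly on $\{|\zeta|\le\frac12\}$ to a non-zero holomorphic function, and the area of the bad set in this disc tends to $0$.

Every M\"obius map has the form $A\circ U$, where $A$ is affine and $U$ is a rotation of the sphere. So, after a rotation, our chart becomes affine in the original coordinate of sphere $0$. This gives $A_0$.

\smallskip\noindent\emph{The inductive step.}
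Suppose that $A_j$ is given, $j<k$. In this chart, $S_j$ is a union of at most $2N$ discs of radius $o(1)/|r_j|$. By (ii), $r_j\to0$. Write the M\"obius map $\zeta\mapsto M_j(e^{x_j}(1+r_j\zeta))$ as $A_{j+1}\circ U$, with $A_{j+1}$ affine and $U$ a rotation. Then
\[
A_{j+1}^{-1}\circ F_j\circ A_j(\zeta)=U\Big(\frac{e^{r_j\zeta}-1}{r_j}\Big),
\]
and these maps converge locally uniformly on $\C$ to a rotation $U_j$. This gives (ii) for $j+1$.

The maps are eventually injective on each compact set, and they send marked points to marked points. So $U_j$ sends finite limit points to limit points, and finite nodes to nodes. The two marked points $M_j(0)$ and $M_j(\infty)$ have coordinates $U(-1/r_j)$ and $U(\infty)$, so $U_j(\infty)$ is a node. Thus $U_j$ sends all limit points to limit points and all nodes to nodes. This gives (i) for $j+1$.

\smallskip\noindent\emph{A Levy curve.}
The points $y_1=U_0(\infty)$ and $y_{j+1}=U_j(y_j)$ are nodes. Let $c_1$ be a small circle around $y_1$, and put $c_{j+1}=U_j(c_j)$. For large $n$, the curve $A_j(c_j)$ is essential in sphere $j$ by (i), and for $j<k$ its image under $F_j$ is homotopic to $A_{j+1}(c_{j+1})$. These curves are homotopic to the cores of annuli whose moduli tend to infinity, so the lengths of the corresponding geodesics tend to $0$.

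The spheres are within Teichm\"uller distance $kd_0$ of each other. Hence all $k$ homotopy classes have geodesic lengths tending to $0$ on sphere $k$. By the collar lemma, they are pairwise disjoint or equal (see \cite{hubbard} for both facts). There are at most $N-3=k-1$ disjoint essential classes, so the classes with some indices $i<j$ coincide. By homotopy lifting, the $j$-th class has a closed lift under $\Theta^{j-i}$ which lies in the $i$-th class. It is a Levy curve, contrary to the assumption.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:real}}]
We have to show that $\Sigma$ has exactly one fixed point. This is trivial for $N=3$. For $N\ge4$, join a point $\tau$ to $\Sigma(\tau)$ by a smooth path of length $d_0$. Every point of this path and of its forward images is moved by $\Sigma$ a distance at most $d_0$. By Proposition~\ref{prop:contr}, the lengths of the images decay geometrically, so $\Sigma^n(\tau)$ converges to a fixed point. The same proposition shows that $\Sigma^k$ would strictly shorten the geodesic between two distinct fixed points, which proves uniqueness.
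\end{proof}

\section{Construction of the semiconjugacy}\label{sec:semi}

\subsection{Lifting monotone maps}

The following lemma does not use conditions (a) and (b).

\begin{lem}\label{lem:lift}
Let $\phi\colon X\to\chat$ be a monotone map of degree one, such that $w_1=\phi(v_1)$ and $w_2=\phi(v_2)$ are distinct. Let $M$ be a M\"obius map with $M(0)=w_1$, $M(\infty)=w_2$, and put $Z=\{*\}\cup f^{-1}(\phi^{-1}\{w_1,w_2\})$. Then there is a continuous map $\phi'\colon X\to\chat$, unique up to adding an element of $2\pi i\Z$, such that
\[
(\phi')^{-1}(\infty)=Z,\qquad M\circ\exp\circ\phi'=\phi\circ f\ \text{ on }X\setminus Z,\qquad \phi'\circ T=\phi'+2\pi i .
\]
It is monotone and has degree one. A homotopy of $\phi$ which leaves the preimages of $w_1$ and $w_2$ unchanged lifts to a homotopy of $\phi'$ satisfying the same three identities.
\end{lem}
\begin{proof}
The set $V=X\setminus\phi^{-1}\{w_1,w_2\}$ is an annulus separating $v_1$ from $v_2$, so $f\colon X\setminus Z\to V$ is a universal covering. Since $\phi$ has degree one, it maps a curve in $V$ which winds once around $v_1$ to a curve in $\chat\setminus\{w_1,w_2\}$ which winds once around $w_1$. Hence $\phi\circ f$ lifts to a map $\phi'\colon X\setminus Z\to\C$ satisfying the last two identities.

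If $K\subset\C$ is compact, then $\phi^{-1}(M(\exp K))$ is compact in $V$, so it is the image under $f$ of a compact set $K'\subset X\setminus Z$. Only finitely many of the sets $\phi'(T^kK')=\phi'(K')+2\pi ik$ meet $K$. So $\phi'$ is proper, and its extension by $\infty$ on $Z$ is continuous. The same argument, with a parameter, applies to a homotopy.

The set $Z$ is connected, since its complement is simply connected. For $z\in\C$, the non-separating continuum $\phi^{-1}(M(e^z))$ has a simply connected neighbourhood in $V$, so it lifts homeomorphically under $f$. The map $\phi'$ is constant on each lift, and equals $z$ on exactly one of them. Thus $\phi'$ is monotone. Its degree over $z$ equals the degree of $\phi$ over $M(e^z)$.
\end{proof}

In the rest of this section we assume conditions (a) and (b) of Theorem~A.

\begin{prop}\label{prop:family}
There are a map $F=M\circ\exp$, a finite set $P\subset\C$ with $F(P)\subset P$ which contains $w_1=M(0)$ and $w_2=M(\infty)$, and a homotopy $\Phi_t\colon X\to\chat$, $t\ge0$, with the following properties.
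\begin{enumerate}[$($a$)$]
\item The sets $\Phi_t^{-1}(p)$, $p\in P$, are the trees of $\YY$ and do not depend on $t$. Moreover, $\Phi_t(v_i)=w_i$.
\item Let $Z=\{*\}\cup f^{-1}(\Phi_0^{-1}\{w_1,w_2\})$. Then $\Phi_{t+1}^{-1}(\infty)=Z$, and outside $Z$ we have $F\circ\Phi_{t+1}=\Phi_t\circ f$ and $\Phi_{t+1}\circ T=\Phi_{t+1}+2\pi i$.
\item For integers $n\ge0$, the map $\Phi_n$ is monotone and has degree one.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\phi\colon X\to\chat$ collapse the trees of $\YY$ to distinct points, and map $X\setminus\YY$ by an orientation-preserving homeomorphism onto the complement of $P_0=\phi(\YY)$. Apply Lemma~\ref{lem:lift} to $\phi$ and a suitable M\"obius map $M_0$. By Lemma~\ref{lem:trees}, each tree of $\YY$ is a fibre of $\phi'$ over a point of $\C$. So $\phi'=\chi_0\circ\phi$ for a continuous map $\chi_0$. The fibres of $\chi_0$ are single points, except over the compact countable set
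\[
\big(\{\infty\}\cup(M_0\circ\exp)^{-1}(P_0)\big)\setminus\phi'(\YY).
\]
Enclose this set in a Jordan domain $\Delta$ whose closure avoids the finite set $\phi'(\YY)$. Then $\chi_0$ is a homeomorphism over $\chat\setminus\Delta$. Extend this restriction to a homeomorphism $\chi$ of the sphere. The maps $\chi$ and $\chi_0$ are joined by a homotopy $\chi_t$ which changes only the values lying in $\overline\Delta$ and keeps them there. In particular, $\chi$ preserves orientation.

Put $\Theta=M_0\circ\exp\circ\chi$. Then $\Theta(P_0)\subset P_0$. If $c$ is a closed curve in $X\setminus\YY$, then the lifts of $\phi\circ c$ under $\Theta$ are the curves $\chi^{-1}\circ\phi'\circ c'$, where $c'$ is a lift of $c$ under $f$. Such a curve is closed exactly when $c'$ is, and then it is homotopic to $\phi\circ c'$ in $\chat\setminus P_0$. By induction and Proposition~\ref{prop:levy}, $\Theta$ has no Levy curve.

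Theorem~\ref{thm:real} gives $\psi_0,\psi_1$ and $F=M\circ\exp$ with $\psi_0\circ\Theta=F\circ\psi_1$. Set
\[
P=\psi_0(P_0)=\psi_1(P_0),\qquad\Phi_0=\psi_0\circ\phi,\qquad\Phi_1=\psi_1\circ\chi^{-1}\circ\phi'.
\]
Then $\Phi_1$ is a lift of $\Phi_0$ in the sense of Lemma~\ref{lem:lift}. The isotopy from $\psi_0$ to $\psi_1$, followed by $\psi_1\circ\chi^{-1}\circ\chi_t$, gives a homotopy $\Phi_t$, $0\le t\le1$, satisfying (a). We continue it to all $t\ge0$ by lifting repeatedly. Property (a) is preserved, because the set $\Phi_{t+1}^{-1}(F^{-1}(P))=f^{-1}(\YY)\setminus Z$ does not depend on $t$, and $F^{-1}(P)\supset P$ is discrete in $\C$.
\end{proof}

\subsection{Shrinking of lifts}

The map $F$ has no critical points, and its poles are simple. Its only singular values $w_1,w_2$ are omitted and have finite orbits in $\C$. A meromorphic map with finitely many singular values has neither wandering nor Baker domains, and each remaining type of periodic Fatou component requires a periodic critical point or an infinite singular orbit \cite{BKL,bergweiler}. So the Julia set of $F$ is $\chat$, and the prepoles are dense.

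Call a spherical disc $B$ \emph{admissible} if it meets $P$ at most at its centre. A univalent branch of $F^{-n}$, $n\ge0$, on $B$ can be composed with the branches of $F^{-1}$, unless it maps the centre to $w_1$ or $w_2$. For $n\ge1$, such a branch omits $\infty$ and all but at most one point of $P$. By Montel's theorem, these branches form a normal family. All limit functions as $n\to\infty$ are constant, since otherwise all iterates of $F$ would be defined on some open set. Thus, on each compact subset of $B$,
\begin{equation}\label{eq:branches}
\text{the branches of $F^{-n}$ are equicontinuous, and their images shrink uniformly as $n\to\infty$.}
\end{equation}
In particular, the cycles in $P$ are repelling.

\begin{lem}\label{lem:shrink}
There are $\delta>0$ and $b_n\to0$ such that every lift under $F^n$ of a path in $\chat\setminus P$ of diameter at most $\delta$ has diameter at most $b_n$.
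\end{lem}
\begin{proof}
Fix discs $W'\Subset W$ centred at $\infty$, with $W\cap P=\emptyset$. Fix discs $W_i$ centred at $w_i$ such that the half-planes $F^{-1}(W_i)$ lie in $W'$. By \eqref{eq:branches}, each $z\in\chat$ is the centre of admissible discs $B_z'\Subset B_z$ with the following property: every branch of $F^{-k}$, $k\ge0$, on $B_z$ which sends $z$ to $w_i$ maps $B_z'$ into $W_i$. Choose a finite cover of the sphere by discs $B_z'$, and let $\delta$ be smaller than its Lebesgue number.

Let $\alpha$ be a path in $B_z'\setminus P$, with successive lifts $\alpha_0=\alpha,\alpha_1,\ldots,\alpha_n$. If $\alpha_n$ is the image of $\alpha$ under a branch of $F^{-n}$ on $B_z$, then \eqref{eq:branches} applies directly. Otherwise $\alpha_k=\xi\circ\alpha$ for some $k<n$ and a branch $\xi$ of $F^{-k}$ with $\xi(z)=w_i$. Then $\alpha_{k+1}$ lies in $W'$, and $\alpha_n$ is its image under a branch of $F^{-(n-k-1)}$ on $W$.

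If $k<n/2$, then $\alpha_n$ is small for large $n$ by the shrinking in \eqref{eq:branches}. If $k\ge n/2$, then $\alpha_k$ is close to $w_i$ for the same reason. So $\alpha_{k+1}$ is close to $\infty$, and $\alpha_n$ is small by equicontinuity. All these estimates are uniform.
\end{proof}

\subsection{Convergence}

The numbers $b_n$ need not be summable, since the preimage of an exponentially small disc around $w_i$ is a half-plane of spherical diameter of order $1/n$. Instead of summing them, we bound the number of short pieces needed to cover a track of the homotopy.

\begin{prop}[{\bf The semiconjugacy}{}]\label{prop:limit}
The maps $\Phi_t$ converge uniformly, as $t\to\infty$, to a monotone map $\Phi$ of degree one, which is constant on every ray. We have $\Phi(*)=\infty$, $\Phi\circ T=\Phi+2\pi i$, and for $x\ne*$,
\begin{equation}\label{eq:semi}
\Phi(x)=\infty\iff\Phi(f(x))\in\{w_1,w_2\},\qquad F(\Phi(x))=\Phi(f(x))\ \text{ if }\Phi(x)\ne\infty .
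\end{equation}
\end{prop}
\begin{proof}
The \emph{track} of $x$ is the path $\beta_x(t)=\Phi_t(x)$, $t\ge0$. By Proposition~\ref{prop:family} and induction on $n$, the path $t\mapsto\beta_x(n+t)$ is either constant or a lift under $F^n$ of a track which avoids $P$.

Let $\nu(m)$ be the least integer such that every track, restricted to $[0,m]$, can be cut into at most $\nu(m)$ paths of diameter at most $\delta$. It is finite by uniform continuity. Choose $n_0\ge1$ with $2b_{n_0}\le\delta$. Two consecutive paths of diameter at most $\delta$ lift under $F^{n_0}$ to a single such path. Therefore
\[
\nu(n_0+m)\le\nu(n_0)+\lceil\nu(m)/2\rceil .
\]
By induction, $\nu(m)\le2\nu(n_0)+1$ for all $m$. Lemma~\ref{lem:shrink} now gives
\[
\diam\beta_x([n,\infty))\le(2\nu(n_0)+1)\,b_n\qquad\text{for all }x\in X .
\]
So $\Phi_t$ converges uniformly. By Proposition~\ref{prop:family}(c), the limit is monotone and has degree one.

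The stated identities follow from Proposition~\ref{prop:family}(b). For the equivalence in \eqref{eq:semi}, note that a lift under $F$ of a convergent path tends to $\infty$ if the limit of the path is $w_1$ or $w_2$, and to a finite point otherwise.

Let $R$ be a ray. If some $f^n(R)$ meets $\YY$, then it is contained in $\YY$. By \eqref{eq:semi}, the connected set $\Phi(R)$ then lies in the countable set $\bigcup_{j\ge0}F^{-j}(P\cup\{\infty\})$, so it is a point. Otherwise all images of $R$ avoid $\YY$ and $Z$. For a compact subarc $\alpha$ of $R$, the path $\Phi_n\circ\alpha$ is then a lift under $F^n$ of the path $\Phi_0\circ f^n\circ\alpha$, which avoids $P$. By Lemma~\ref{lem:basic}(b), the latter has diameter at most $\delta$ for large $n$. Hence $\diam\Phi_n(\alpha)\le b_n\to0$, and $\Phi$ is constant on $R$.
\end{proof}

\subsection{Fibres}

Let $\gamma=\Phi|_\Eq$.

\begin{lem}\label{lem:fibres}
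There is $L\in\N$ such that $\gamma^{-1}(z)$ has fewer than $L$ points whenever the orbit of $z$ under $F$ stays in $\C$. All other fibres of $\gamma$ are countable.
\end{lem}
\begin{proof}
Since $\gamma\circ T=\gamma+2\pi i$,
\begin{equation}\label{eq:inj}
\sigma\text{ is injective on }\gamma^{-1}(z)\text{ for every }z\in\C .
\end{equation}
The cycles in $P$ are repelling. So there is $r>0$ such that, for every orbit $z_n=F^n(z)$ in $\C$, the spherical disc $B_n$ of radius $r$ around $z_n$ is admissible for infinitely many $n$. Choose $L$ so that among any $L$ points of $\Eq$, some two are joined by a possibly degenerate arc $J$ with $\diam\gamma(J)<r$.

Suppose that $\gamma^{-1}(z)$ contains $L$ distinct points, and take $n$ such that $B_n$ is admissible. For two of these points $s\ne t$, there is an arc $J$ from $\sigma^n(s)$ to $\sigma^n(t)$ with $\gamma(J)\subset B_n$. The values $w_1,w_2$ are omitted, so none of $z_1,\ldots,z_n$ equals them. Hence, for $0\le j\le n$, there is a branch $\xi_j$ of $F^{-j}$ on $B_n$ with $\xi_j(z_n)=z_{n-j}$, and $\xi_j(B_n)$ avoids $w_1,w_2$ for $j<n$.

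Let $J_j$ be the lift of $J$ under $\sigma^j$ which starts at $\sigma^{n-j}(s)$. By \eqref{eq:semi} and uniqueness of lifts, we obtain inductively $\gamma\circ J_j=\xi_j\circ\gamma\circ J$. So $\gamma$ takes the value $z_{n-j}$ at the end of $J_j$. By \eqref{eq:inj} and induction, this end is $\sigma^{n-j}(t)$. Thus $J_n$ joins $s$ to $t$. For large $n$, this contradicts \eqref{eq:arcs}.

In particular, the set $\gamma^{-1}(\infty)=\{*\}\cup\sigma^{-1}(\gamma^{-1}\{w_1,w_2\})$ is countable. By \eqref{eq:inj}, so are the fibres over the prepoles.
\end{proof}

\begin{prop}\label{prop:exist}
The fibres of $\Phi$ are the classes of $\approx$. Hence $F$ is a mating of $E_1$ and $E_2$.
\end{prop}
\begin{proof}
The map $\Phi$ is continuous and constant on rays, so it is constant on the classes of $\approx$. Since $\approx$ is closed, the quotient $X/{\approx}$ is compact and metrizable. The image of a fibre of $\Phi$ in this quotient is connected, as $\Phi$ is monotone. It is countable by Lemmas~\ref{lem:basic}(a) and~\ref{lem:fibres}. So it is a single point.
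\end{proof}

\section{The mating criterion: proofs of Theorems A and B}\label{sec:proofAB}

We now drop conditions (a) and (b), and consider an arbitrary pair $F,\Phi$ as in Definition~\ref{defn:mating}. Put $w_i=\Phi(v_i)$ and $\gamma=\Phi|_\Eq$. By Lemma~\ref{lem:basic}(a), $\gamma$ is surjective.

\begin{lem}\label{lem:form}
The map $\Phi$ is monotone, and $w_1\ne w_2$. After an affine change of coordinate, $F=M\circ\exp$ with $M(0)=w_1$, $M(\infty)=w_2$. Moreover, $\Phi\circ T=\Phi+2\pi i$ and \eqref{eq:semi} holds.
\end{lem}
\begin{proof}
The components of the fibres of $\Phi$ are the classes of a closed equivalence relation, by the monotone-light factorization \cite{whyburn}. Each ray lies in one of them. By the minimality of $\approx$, the map $\Phi$ is monotone.

Let $Z=\{*\}\cup f^{-1}(\Phi^{-1}\{w_1,w_2\})$. Whether or not $w_1=w_2$, the components of $X\setminus Z$ are simply connected, so $Z$ is connected. Its image lies in the countable set $\{\infty\}\cup F^{-1}\{w_1,w_2\}$, and hence $\Phi(Z)=\{\infty\}$. The relation $\approx$ is $T$-invariant and $T(*)=*$. So $\Phi^{-1}(\C)$ is a non-empty connected $T$-invariant subset of $X\setminus Z$. If $w_1=w_2$, then $X\setminus Z$ is the preimage under $f$ of a simply connected domain, and $T$ preserves none of its components. Therefore $w_1\ne w_2$.

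Let $\Phi'$ be a lift of $\Phi$ given by Lemma~\ref{lem:lift}. It is constant on rays, and hence on the fibres of $\Phi$. Conversely, each fibre of $\Phi'$ is connected and has countable image under $\Phi$, so $\Phi$ is constant on it. Thus $\Phi'=\chi\circ\Phi$ for a homeomorphism $\chi$ which fixes $\infty$. On $\C$ we have $F=M\circ\exp\circ\chi$, so $\chi$ is holomorphic, and hence affine. In the coordinate $\chi$, the assertions follow from Lemma~\ref{lem:lift}.
\end{proof}

\begin{proof}[Proof of Theorem~A]
By Proposition~\ref{prop:exist}, conditions (a) and (b) are sufficient. Suppose now that a mating exists, normalized as in Lemma~\ref{lem:form}.

\smallskip\noindent\emph{Necessity of} (a).
If $\gamma$ is constant on an interval $J\subset\R$, then by \eqref{eq:semi} it takes at most two values on the connected set $\sigma(J)$, so it is constant there. Every open arc contains an interval which some iterate of $\sigma$ maps onto $\Eq$. Since $\gamma$ is surjective, it is not constant on any open arc.

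If $E_1,E_2$ lay in conjugate limbs, then two closed rays would form a Jordan curve contained in a fibre of $\Phi$. Fibres do not separate $X$, so this fibre would contain one side of the curve. That side contains an open arc of $\Eq$, which is a contradiction.

\smallskip\noindent\emph{Necessity of} (b).
By symmetry, suppose that $f^k(v_1)$ is ray-connected to $v_2$. Then $\Phi(f^k(v_1))=w_2\ne w_1$, so $k\ge1$, and $\Phi(f^{k-1}(v_1))=\infty$ by \eqref{eq:semi}. Hence $F^j(w_1)=\infty$ for some $j\ge0$. Let $\iota$ be the local inverse of $F^j$ with $\iota(\infty)=w_1$. Then $M^{-1}(\iota(\zeta))=a/\zeta+O(\zeta^{-2})$ with $a\ne0$. For large $\rho$, the function
\[
\xi(\zeta)=\log M^{-1}(\iota(\zeta)),\qquad\zeta\in\Pi=\{\Re\zeta<0,\ |\zeta|>\rho\},
\]
is a branch of $F^{-(j+1)}$. It satisfies $\Re\xi<0$ and $|\xi'|\le\frac12$, and $\Im\xi$ is bounded. Choose the branch of the logarithm so that $\Im\xi>\rho$. Then $\xi$ maps $\Pi$ into the convex subset $\{\Re\zeta<0,\ \Im\zeta>\rho\}$ of $\Pi$. So every orbit of $\xi$ is bounded. On the other hand, $\xi(\zeta)\to\infty$ as $\zeta\to\infty$.

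The closed set $\gamma^{-1}(w_1)$ is neither empty nor equal to $\Eq$. So there is a half-open arc on which $\gamma$ takes values in a small punctured disc around $w_1$, and tends to $w_1$ at the open end. Let $J_0$ be a lift of this arc under $\sigma$. Then $\gamma\circ J_0$ is a path in $\Pi$ which tends to $\infty$.

By Lemma~\ref{lem:form}, every lift under $F$ of a path $\gamma\circ J$ has the form $\gamma\circ J'$, where $J'$ is a lift of $J$ under $\sigma$. Hence $\xi^n\circ\gamma\circ J_0=\gamma\circ J_n$ for some lift $J_n$ of $J_0$ under $\sigma^{n(j+1)}$. The sets $\gamma(J_n)$ are unbounded, and they all meet one bounded set. So their spherical diameters are bounded away from $0$, whereas $\diam J_n\to0$ by \eqref{eq:arcs}. This contradicts the uniform continuity of $\gamma$.

\smallskip\noindent\emph{Uniqueness.}
Let $F,\Phi$ be the mating constructed in Section~\ref{sec:semi}, and let $\tilde F,\tilde\Phi$ be another one, normalized as in Lemma~\ref{lem:form}. Then $\tilde\Phi=h\circ\Phi$ for an orientation-preserving homeomorphism $h$ with $h(\infty)=\infty$ and $h\circ F=\tilde F\circ h$. In the notation of Proposition~\ref{prop:family}, we have $h\circ\psi_0\circ\Theta=\tilde F\circ h\circ\psi_1$. By the uniqueness in Theorem~\ref{thm:real}, $h$ is isotopic relative to $P$ to a M\"obius map $A$. Lifting the isotopy, we obtain an affine map $A'$ with $A\circ F=\tilde F\circ A'$ and $A'=h=A$ on $P$. Since $P$ has at least three points, $A'=A$.
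\end{proof}

\begin{proof}[Proof of Theorem~B]
By Theorem~A, conditions (a) and (b) hold. So the given pair $F,\Phi$ differs from the one constructed in Section~\ref{sec:semi} by a homeomorphism which fixes $\infty$ and conjugates the two meromorphic maps. The assertions now follow from Lemma~\ref{lem:form}, the surjectivity of $\gamma$, and the results of Section~\ref{sec:semi}, in particular Lemma~\ref{lem:fibres}.
\end{proof}

\section{Examples: proof of Theorem C}\label{sec:proofC}

We begin with a simple test for condition (a). Let $I_i$ be the $i$-interval which contains $u^i$.

\begin{lem}\label{lem:test}
If $I_1\cap I_2=\emptyset$, then $E_1$ and $E_2$ do not lie in conjugate limbs.
\end{lem}
\begin{proof}
Suppose that distinct periodic rays $R_s,R_t$ land at a fixed point in $H_i$. Then so do all their images. By (R3), all shifts of $s$ and $t$ lie in one $i$-interval. By \eqref{eq:entries}, $u^i$ lies between two of these shifts, so this interval is $I_i$. If this happens for both $i=1$ and $i=2$, then $s\in I_1\cap I_2$.
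\end{proof}

\begin{proof}[Proof of Theorem~C]
Let $\kappa=\ln2\pi-\frac{3\pi i}2$ and $z_0=\kappa+2\pi i$. Since $e^\kappa=2\pi i$, we have $E(\kappa)=E(z_0)=z_0$. The principal branch of $\log(z-\kappa)$ maps the strip $\{|\Im z|\le\pi\}$ into itself. It fixes $z_0$, and its derivative there has modulus at most $2/\pi$. It also maps tails of the ray $g_{\overline0}$ to longer tails of this ray, where $\overline0=000\ldots$. Hence $g_{\overline0}$ lands at $z_0$, and $g_{(-1)\overline0}$ lands at $\kappa$.

To prove (a), let $E_1=E_2=E$. Then we can take $u^1=(-1)\overline0$ and $u^2=1\overline0$, so that
\[
I_1=\big((-1)(-1)\overline0,\ 0(-1)\overline0\big),\qquad I_2=\big(01\overline0,\ 11\overline0\big).
\]
These intervals are disjoint, so condition (a) of Theorem~A holds. By \eqref{eq:entries}, two distinct rays of period one cannot land together. Hence the edge $Y=\overline{R_{\overline0}}$ is a whole ray class. It contains $f^k(v_i)$ for $k\ge1$ and $i=1,2$, while the classes of $v_1$ and $v_2$ are $T^{-1}(Y)$ and $T(Y)$. So condition (b) holds as well.

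Let $F=M\circ\exp$ be the mating, translated so that $\Phi(Y)=\{0\}$. Then $F(0)=0$, and the relation $\Phi\circ T=\Phi+2\pi i$ gives $w_1=-2\pi i$, $w_2=2\pi i$. These three conditions determine $M$, and
\[
F(z)=2\pi i\,\frac{e^z-1}{e^z+1}.
\]
Finally, $F(2iw)/(2i)=\pi i\tan w$, and by Theorem~B the map $\Gamma(x)=\gamma(2x)/(2i)$ has the required properties.

To prove (b), we use the classification theorem of \cite{LSV}: for every strictly preperiodic address starting with $0$, there is a post-singularly finite exponential map whose ray with this address lands at the singular value. Adding $2\pi in$ to the parameter adds $n$ to all entries. So for each $n\ge2$ there is such a map $E_1$ with $u^1=n1\overline0$. By (R2), this gives infinitely many maps. Let $E_2=E$. The interval $I_1=\big((n-1)n1\overline0,\ nn1\overline0\big)$ is disjoint from $I_2$, so $E_1$ and $E_2$ do not lie in conjugate limbs. However, the ray $R_{1\overline0}$ joins $E_1(v_1)$ to $v_2$. By Theorem~A, there is no mating.
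\end{proof}

\end{document}
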